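# When invariant measures come from compact groups (a structure theorem for invariant random expansions with algebraicity)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for all probability measure-preserving actions of $\mathrm{Aut}(M)$, where $M$ is an $\omega$-categorical structure with weak elimination of imaginaries whose algebraic closure is generated by freely amalgamating operations. Every invariant random expansion of $M$, in any arity, can be generated by repeatedly choosing a uniformly random point on an orbit of a compact group. The theorem applies to the homeomorphism group of the Cantor set and to the infinite general linear, symplectic, orthogonal and unitary groups over finite fields. It needs no amenability, Ramsey property or higher amalgamation. It also describes the invariant Keisler measures of these structures.

**MSC classes:** 03C15, 60G09, 37A15, 22F50.

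## 1. Introduction

Let $M$ be a countable structure. An **invariant random expansion** of $M$ is an $\mathrm{Aut}(M)$-invariant probability measure on the space of expansions of $M$ by countably many relations. The following problem is the $\omega$-categorical case of [Ald85, Problem 12.18].

**Problem 1.** Describe the invariant random expansions of an $\omega$-categorical structure.

For a pure set, the Aldous–Hoover theorem [Ald81, Hoo] generates them all from independent variables attached to finite subsets. Algebraic closure creates other sources of randomness. For example, let $M$ be the Boolean algebra of clopen subsets of the Cantor set, and consider the compact group
$$\{\xi\in\mathbb T^M\mid \xi_{a\vee b}=\xi_a\xi_b\text{ whenever }a\wedge b=0\}.\tag{1.1}$$
Its Haar measure is invariant. If $a,b$ are disjoint and non-zero and $a\vee b\ne1$, then $\xi_a,\xi_b,\xi_{a\vee b}$ are pairwise independent, yet any two determine the third.

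We show that, for a large class of structures, iterating constructions of this kind produces everything. An **orbit tower** (Definition 2.7) is a countable well-ordered sequence of random arrays of finite-dimensional vectors, indexed by tuples from $M$, with invariant joint law. Given the earlier arrays, each one is required to be uniformly distributed on an orbit of a compact group acting coordinatewise by unitary matrices.

**Theorem A** (Corollary 5.1). *Let $M$ be the countable atomless Boolean algebra, or a countably infinite vector space over a finite field, possibly with a non-degenerate symplectic, quadratic or Hermitian form. Then the invariant random expansions of $M$ are exactly the laws of equivariant measurable functions of orbit towers.*

These structures have **free algebraic closure** (Definition 2.1). This means that they weakly eliminate imaginaries, that algebraic closure is generated by definable operations, and that two closed sets can be placed in free position with respect to those operations. The other relations of $M$ need not amalgamate freely. Our main result treats all such structures, and all extensions of measure-preserving actions.

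**Theorem B** (Theorem 4.5). *Let $M$ be $\omega$-categorical with free algebraic closure. Let $\mathcal X$ be a probability measure-preserving action of $\mathrm{Aut}(M)$ and let $\mathcal Y$ be a factor of it. Then $\mathcal X$ is, over $\mathcal Y$, a factor of an orbit tower over $\mathcal Y$.*

Earlier work on Problem 1 restricts either the structure or the expansion. Representations in all arities were obtained by Kallenberg for $(\mathbb Q,<)$ [Kal], and by Crane and Towsner [CT] and Ackerman [Ack] under disjoint $n$-amalgamation for all $n$. Jahel and Tsankov [JT] and Tsankov [Tsa24] prove de Finetti theorems for unary expansions of structures without algebraicity. Braunfeld, Jahel and Marimon [BJM] prove exchangeability of slowly growing expansions of many structures with forbidden configurations.

With algebraicity, the closest result is due to Candela, González-Sánchez and Szegedy [CGS]. They use nilspaces to represent the affine-invariant processes indexed by the points of $\mathbb F_2^{(\omega)}$. Vector spaces over finite fields are proposed as a case study at the end of [BJM], and in [Tsa24] a classification under general hypotheses is described as currently out of reach. Theorem B has general hypotheses and places no restriction on the expansion. In exchange it is less explicit than the results above, since it does not list the compact groups which occur.

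Here is the idea of the proof for a vector space $V$. Extend the process to $V\oplus W$, with $W$ infinite-dimensional, and thicken each finite subspace $A\leq V$ to $A\oplus W$. The shears $v\mapsto v+\varphi(v)$, for linear $\varphi\colon V\to W$, preserve all the thickened subspaces at once. Hence the dichotomy between compact and weakly mixing extensions, due to Furstenberg [Fur] and Zimmer [Zim], can be applied to all of them simultaneously, in the spirit of [FK]. Weak mixing gives independence. Compactness gives orbits of compact groups, as in Mackey's theory of cocycles.

Two difficulties arise in general. First, we need a substitute for the projection $V\oplus W\to V$. We use a generic homomorphism, of the kind studied by Kubiś [Kub] and Pech and Pech [PP], and show that it preserves the properties of stabilisers on which the argument rests. Second, the compact groups are found in the thickening, where they depend on auxiliary randomness. We remove this dependence by encoding the relevant variables as contractions of tensors, and then forgetting the bases in which the tensors were written.

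### 1.1 Structure of the paper and notation

Section 2 contains definitions, examples and analytic tools. Section 3 constructs the thickening and involves no probability. Section 4 proves Theorem B. Section 5 draws consequences, including for invariant Keisler measures, and Section 6 lists some questions.

Throughout, $M$ is countable and $\omega$-categorical, and $G=\mathrm{Aut}(M)$. Subscripts on groups denote pointwise stabilisers. A partial map is **elementary** if it agrees with an element of $G$ on each finite subset of its domain. Probability spaces are standard, and $\sigma$-algebras are taken modulo null sets. Inner products are linear in the first variable.

## 2. Preliminaries

### 2.1 Free algebraic closure

Let $\Sigma$ be a set of $\emptyset$-definable partial operations on $M$, possibly including constants. A **subalgebra** is a subset closed under $\Sigma$. We write $\langle X\rangle$ for the subalgebra generated by $X$, which is finite when $X$ is. The letters $A,C,R,S,T,U,W$ will denote finite subalgebras.

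A **homomorphism** on a subalgebra is a map $\lambda$ from it to $M$ such that, whenever $\sigma\in\Sigma$ is defined at $\bar a$, it is defined at $\lambda\bar a$ and $\sigma(\lambda\bar a)=\lambda\sigma(\bar a)$. Elementary maps are homomorphisms. A homomorphism is determined by its values on generators, and preimages of subalgebras are subalgebras.

For $R\subseteq T\cap U$, we say that $U$ is **free from $T$ over $R$**, written $T\downarrow_RU$, if any two homomorphisms on $T$ and $U$ which agree on $R$ extend to a homomorphism on $\langle T,U\rangle$.

**Definition 2.1.** The structure $M$ has **free algebraic closure** if it weakly eliminates imaginaries and, for some $\Sigma$:

- **(F1)** $\mathrm{acl}(X)=\langle X\rangle$ for every finite $X\subseteq M$;
- **(F2)** whenever $R\subseteq T\cap U$, there is $g\in G_R$ with $T\downarrow_R gU$.

From now on, $M$ has free algebraic closure. Call a topological group **connected** if it has no proper open subgroup of finite index. Then
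$$G_S\text{ is connected, and }\langle G_S,G_T\rangle=G_{S\cap T}.\tag{2.1}$$
Indeed, weak elimination of imaginaries says that each open $V\leq G$ contains some $G_{\bar b}$ with finite index. If $V$ contains a finite index subgroup of $G_S$, then $\bar b$ lies in $\mathrm{acl}(S)=S$. Both assertions follow.

**Lemma 2.2.** *Let $R\subseteq T\cap U$.*

1. *Suppose that $g\in G_R$ and $T\downarrow_R gU$, and that some homomorphism is the identity on $T$ and agrees with $g$ on $U$. Then $T\downarrow_RU$.*
2. *If $T\downarrow_RU$, then $T\cap U=R$, and $S\downarrow_RU$ whenever $R\subseteq S\subseteq T$.*
3. *If $T\downarrow_RU$ and $T\subseteq W$, then $W\downarrow_RgU$ for some $g\in G_T$.*

*Proof.* (1) Given $\alpha$ on $T$ and $\beta$ on $U$ which agree on $R$, extend $\alpha$ and $\beta g^{-1}$ to $\langle T,gU\rangle$. Then compose with the given homomorphism.

(2) Any point outside $R$ is moved by some $g\in G_R$, while $\mathrm{id}_T$ and $g|_U$ must have a common extension. So $T\cap U=R$. Next, choose $g\in G_R$ with $S\downarrow_RgU$. The maps $\mathrm{id}_T$ and $g|_U$ extend to a homomorphism, so (1) gives $S\downarrow_RU$.

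(3) Choose $g\in G_T$ with $W\downarrow_T g\langle T,U\rangle$. Extend homomorphisms first to $\langle T,gU\rangle$ and then to $\langle W,gU\rangle$. $\square$

### 2.2 Some examples

**Examples 2.3.**

(a) *Boolean algebras.* Let $M$ be the countable atomless Boolean algebra, so that $G$ is the homeomorphism group of the Cantor set. Let $\Sigma$ be the Boolean operations. The pushout of $T$ and $U$ over $R$ is finite and contains both, with intersection $R$. Embedding it in $M$ over $T$ gives (F2), and iterating gives (F1). Every open subgroup lies between the pointwise and setwise stabilisers of a finite subalgebra [Tru], which gives weak elimination of imaginaries.

(b) *Other varieties.* The same argument proves (F2) for the Fraïssé limit of the finite members of any locally finite variety of finite signature, whenever these form a Fraïssé class. Such a limit is therefore covered if it satisfies (F1) and weakly eliminates imaginaries.

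(c) *Modules with extra structure.* Let $M$ be an expansion of a module in which algebraic closure is linear span, and let $\Sigma$ be the module operations. By Neumann's lemma we can arrange $T\cap gU=R$. Then $T+gU$ is the pushout, so (F2) holds. Pure vector spaces over finite fields, and those with a non-degenerate classical form, are of this kind and weakly eliminate imaginaries [CH, Section 2.3].

(d) *No algebraicity.* With $\Sigma=\emptyset$, freeness is disjointness over $R$. So Definition 2.1 includes all structures with no algebraicity and weak elimination of imaginaries, such as finitely homogeneous structures with free amalgamation [Con].

### 2.3 Systems and orbit towers

For a unitary representation and a subgroup $V$, write $P_V$ for the projection onto the $V$-fixed vectors.

**Fact 2.4** ([Tsa12, Theorem 4.2]; see [JT, Fact 3.1]). *Let $\Gamma$ be a closed oligomorphic permutation group on a countable set. Every continuous unitary representation of $\Gamma$ embeds in a direct sum of representations $\ell^2(\Gamma/V)$ with $V$ open.*

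**Corollary 2.5.** *If $V_1,V_2\leq\Gamma$ are open and connected, then $P_{V_1}P_{V_2}=P_{\langle V_1,V_2\rangle}$ in every continuous unitary representation.*

*Proof.* The finite orbits of $V_i$ on $\Gamma/V$ are fixed points. So $P_{V_i}$ acts on $\ell^2(\Gamma/V)$ by restriction to these points, and the identity holds there. It passes to sums and subrepresentations. $\square$

A **system** is a probability space with a continuous measure-preserving action of $G$ on its $\sigma$-algebra $\mathcal X$. We denote the system by $\mathcal X$. Its **factors** are the invariant sub-$\sigma$-algebras.

Let $\mathcal X_S$ consist of the events fixed by $G_S$. By continuity these algebras generate $\mathcal X$. From (2.1) and Corollary 2.5 we obtain the theorem of Jahel and Tsankov [JT] in our setting:
$$\mathcal X_S\text{ and }\mathcal X_T\text{ are independent over }\mathcal X_{S\cap T}.\tag{2.2}$$

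**Definition 2.6.** Let $I$ be a countable $G$-set, each orbit of which is isomorphic to the orbit of a finite tuple from $M$. An **array** is a family $(F_i)_{i\in I}$ of random vectors $F_i\in\mathbb C^{r_i}$ in a system, with $gF_i=F_{gi}$ for all $g\in G$.

An **orbit measure** on $\prod_i\mathbb C^{r_i}$ is the law of $uv$, where $v$ is a fixed point of the product and $u$ is Haar distributed in a closed subgroup of $\prod_i\mathrm U(r_i)$.

**Definition 2.7.** A system is an **orbit extension** of its factor $\mathcal Y$ if it is generated by $\mathcal Y$ and an array whose conditional law given $\mathcal Y$ is almost surely an orbit measure.

An **orbit tower over $\mathcal Y$** is a system $\mathcal T$ with an increasing chain of factors $(\mathcal T_\alpha)_{\alpha\leq\eta}$, for a countable ordinal $\eta$ called the **height**, such that:

- $\mathcal T_0=\mathcal Y$ and $\mathcal T_\eta=\mathcal T$;
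- each $\mathcal T_{\alpha+1}$ is an orbit extension of $\mathcal T_\alpha$;
- at limit ordinals, $\mathcal T_\alpha$ is generated by the earlier terms.

When $\mathcal Y$ is trivial we simply speak of an orbit tower.

**Examples 2.8.** Independent uniform variables on the circle form an orbit extension, and so does Haar measure on (1.1). Given an invariant random alternating form on $\mathbb F_2^{(\omega)}$, a uniformly random quadratic form which polarises to it gives an orbit extension. Here the orbit depends on the base. The random hypergraphing of a parity hypergraph in [BJM, Section 3.4] is another example.

### 2.4 Relative eigenvectors

We need some facts from Furstenberg–Zimmer theory. We include proofs, since our actions need not be ergodic.

Let a group $\Lambda$ act on a probability algebra, and let $\mathcal B$ be an invariant sub-$\sigma$-algebra. A **$\Lambda$-eigenvector** is a bounded random vector $x\in\mathbb C^r$ such that, for each $\gamma\in\Lambda$, we have $\gamma x=ux$ for some $\mathcal B$-measurable unitary matrix $u$.

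Let $\mathcal Z(\Lambda)$ be generated by $\mathcal B$ and all $\Lambda$-eigenvectors. Eigenvectors are closed under tensor products and complex conjugation. Hence the $L^\infty(\mathcal B)$-span of their coordinates is dense in $L^2(\mathcal Z(\Lambda))$.

A **kernel** is a bounded function $\kappa$ on the relatively independent square over $\mathcal B$ with $\kappa(\omega,\omega')=\overline{\kappa(\omega',\omega)}$. If $x$ is an eigenvector, then $\kappa_x(\omega,\omega')=\langle x(\omega),x(\omega')\rangle$ is a $\Lambda$-invariant kernel.

**Lemma 2.9.** *Write $\mathcal Z=\mathcal Z(\Lambda)$, and let $\mathcal A,\mathcal A_1,\dots,\mathcal A_k\supseteq\mathcal B$ be $\Lambda$-invariant $\sigma$-algebras.*

1. *$\mathcal Z$ and $\mathcal A$ are independent over $\mathcal Z\cap\mathcal A$. This intersection is generated by $\mathcal B$ and the $\mathcal A$-measurable eigenvectors.*
2. *Every $\Lambda$-invariant kernel is $\mathcal Z\otimes\mathcal Z$-measurable.*
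3. *If the $\mathcal A_j$ are independent over $\mathcal B$, then $\mathcal Z\cap\bigvee_j\mathcal A_j=\bigvee_j(\mathcal Z\cap\mathcal A_j)$.*
4. *If $\Lambda_1,\Lambda_2\leq\Lambda$ satisfy $P_{\Lambda_1}P_{\Lambda_2}=P_\Lambda$ on the relative square, then $\mathcal Z(\Lambda_1)$ and $\mathcal Z(\Lambda_2)$ are independent over $\mathcal Z$.*

*Proof.* (1) If $x$ is an eigenvector, so is $\mathbb E[x\mid\mathcal A]$, with the same unitaries. Both assertions follow by density.

(2) Disintegrate over $\mathcal B$. On almost every fibre, $\kappa$ defines a compact self-adjoint operator. Consider the sum of its eigenspaces with eigenvalues of modulus at least $\varepsilon$. It has dimension at most $\|\kappa\|_\infty^2/\varepsilon^2$, and its unit vectors are bounded by $\|\kappa\|_\infty/\varepsilon$. This measurable field of subspaces is $\Lambda$-invariant. So a measurable orthonormal basis, padded with zeros, is an eigenvector. Now let $\varepsilon\to0$ in the spectral expansion of $\kappa$.

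(3) By induction we may take $k=2$. Let $x$ be an eigenvector measurable for $\mathcal A_1\vee\mathcal A_2$. On each fibre it is a function $x(\omega_1,\omega_2)$ of two independent variables. The kernel
$$\kappa(\omega_1,\omega_1')=\int\langle x(\omega_1,\omega_2),x(\omega_1',\omega_2)\rangle\,d\omega_2$$
is invariant. The closure of the range of its operator contains the coordinates of $x(\cdot,\omega_2)$ for almost all $\omega_2$. By (2), applied within $\mathcal A_1$, the vector $x$ depends on $\omega_1$ only through $\mathcal Z\cap\mathcal A_1$. The same holds for $\omega_2$, and we conclude by (1).

(4) Let $x'$ and $y$ be eigenvectors for $\Lambda_1$ and $\Lambda_2$ respectively. Then $x=x'-\mathbb E[x'\mid\mathcal Z]$ is also a $\Lambda_1$-eigenvector, and
$$\sum_{p,q}\big\|\mathbb E[x_p\overline{y_q}\mid\mathcal B]\big\|_2^2=\langle\kappa_x,\kappa_y\rangle=\langle\kappa_x,P_\Lambda\kappa_y\rangle=0.$$
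The last equality uses (2) for the invariant kernel $P_\Lambda\kappa_y$. By density, $L^2(\mathcal Z(\Lambda_1))\ominus L^2(\mathcal Z)$ is orthogonal to $L^2(\mathcal Z(\Lambda_2))$. $\square$

**Lemma 2.10.** *Suppose that every $\Lambda$-invariant event lies in $\mathcal B$. Then the conditional law $\nu$, given $\mathcal B$, of a countable family $x=(x_i)$ of $\Lambda$-eigenvectors is almost surely an orbit measure.*

*Proof.* The family takes values in a product $D$ of closed balls centred at $0$. The compact group $\mathbb U=\prod_i\mathrm U(r_i)$ acts on $D\times\mathrm{Prob}(D)$ with compact metrisable quotient.

Each $\gamma\in\Lambda$ moves the random pair $(x,\nu)$ by a $\mathcal B$-measurable element of $\mathbb U$. So the $\mathbb U$-orbit of this pair is $\Lambda$-invariant, and hence $\mathcal B$-measurable. On almost every fibre, $\nu$ is therefore concentrated on a single orbit of its own stabiliser in $\mathbb U$. It must be the unique invariant probability measure on that orbit. $\square$

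## 3. Thickening a structure

### 3.1 The generic homomorphism

**Lemma 3.1.** *There are a subalgebra $N\subseteq M$ and a homomorphism $\pi\colon N\to M$ with the following property.*

**(E)** *If $S\subseteq N$, $S\subseteq T\subseteq M$, and $\lambda\colon T\to M$ is a homomorphism extending $\pi|_S$, then some $g\in G_S$ satisfies $gT\subseteq N$ and $\pi g|_T=\lambda$.*

*Moreover, there is an elementary map $s\colon M\to N$ with $\pi s=\mathrm{id}$.*

*Proof.* We build an increasing chain of homomorphisms $\pi_n$ on finite subalgebras $T_n$, starting with the identity on $\langle\emptyset\rangle$. Given a requirement $(S,T,\lambda)$ with $S\subseteq T_n$, choose $g\in G_S$ with $T_n\downarrow_SgT$. Let $\pi_{n+1}$ extend $\pi_n$ and $\lambda g^{-1}$. There are countably many requirements, so we can meet them all.

We build $s$ along an exhaustion of $M$ by finite subalgebras, again starting with $\langle\emptyset\rangle$. If $s$ is defined on $C\subseteq C'$, extend it to $k\in G$. Applying (E) to $k^{-1}\colon kC'\to M$ gives $g\in G_{sC}$, and $gk|_{C'}$ is the required extension. $\square$

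We think of $\pi^{-1}(A)$ as a thickening of $A$. Let $\Gamma$ be the group of elementary permutations $\gamma$ of $N$ such that $\pi\gamma=\bar\gamma\pi$ for some $\bar\gamma\in G$. Since $\pi$ is onto, $\bar\gamma$ is unique. We regard $\Gamma$ as a closed permutation group on $N\sqcup M$, acting on $M$ through $\bar\gamma$.

Let $H$ be the kernel of $\gamma\mapsto\bar\gamma$. For $S\subseteq N$ and $C\supseteq\pi S$, put
$$\Gamma_{S,C}=\{\gamma\in\Gamma\mid\gamma|_S=\mathrm{id},\ \bar\gamma|_C=\mathrm{id}\}.$$
These groups form a basis of open subgroups of $\Gamma$.

**Lemma 3.2.**

1. *Let $S\subseteq N$, let $e\colon S\to N$ be elementary, and let $g\in G$ satisfy $\pi e=g\pi$ on $S$. Then $e$ extends to some $\gamma\in\Gamma$ with $\bar\gamma=g$.*
2. *$\Gamma$ is oligomorphic on $N\sqcup M$.*
3. *If $T,U\subseteq N$ and $S\subseteq T\cap U$, then $U\downarrow_ShT$ for some $h\in H_S$.*

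*Proof.* (1) Let $S\subseteq T\subseteq N$, and extend $e$ to $k\in G$. The homomorphism $g\pi k^{-1}$ on $kT$ extends $\pi|_{eS}$. So (E) extends $e$ to $T$, preserving the equation $\pi e=g\pi$. The same applies to $e^{-1}$ and $g^{-1}$, and we go back and forth.

(2) Homomorphisms are determined by their values on generators. So, by (1), the $\Gamma$-orbit of $(\bar a,\bar c)\in N^m\times M^n$ is determined by the $G$-orbits of $\bar a$ and of $(\pi\bar a,\bar c)$.

(3) Choose $g\in G_S$ with $U\downarrow_SgT$, and extend $\pi|_U$ and $\pi g^{-1}$ to $\langle U,gT\rangle$. Apply (E) over $U$, and then (1). $\square$

### 3.2 Stabilisers in the thickening

Our next aim is the analogue of (2.1) for $\Gamma$. The main point is that an equivalence relation which is only defined in the thickening can be extended to $M$, by comparing tuples through a third one in free position.

**Lemma 3.3.** *Let $R\subseteq T\subseteq N$ and $H_T\leq V\leq H_R$. If $T\downarrow_RvT$ for some $v\in V$, then $V=H_R$.*

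*Proof.* A *copy* is an elementary map $T\to M$ fixing $R$ pointwise. Call a copy *special* if it is $h|_T$ for some $h\in H_R$. For special copies, write $h|_T\sim h'|_T$ when $hV=h'V$.

Call a finite family of copies $e_i$ *compatible* if the maps $\pi e_i^{-1}$ extend to a single homomorphism. By (E) and Lemma 3.2(1), this holds exactly when some element of $G_R$ makes all the $e_i$ special. The resulting special family is unique up to $H_R$, again by Lemma 3.2(1). Thus $\sim$ extends to a symmetric $G_R$-invariant relation on compatible pairs, which is transitive on compatible triples.

Say that a copy $u$ is *free from* $W$ if $W\downarrow_RuT$. We have two observations.

- (i) A compatible family with images in $W$ remains compatible after adding a copy which is free from $W$.
- (ii) If $eT\subseteq W$, then some $u$ free from $W$ satisfies $e\sim u$.

The first is the definition of freeness. For the second, translate the pair $(\mathrm{id}_T,v|_T)$ and apply Lemma 2.2(3).

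*Claim.* Let $u,u'$ be free from $W=\langle eT,e'T\rangle$. If $e\sim u\sim e'$ and $e\sim u'$, then $e'\sim u'$.

By Lemma 2.2(3), some $G_W$-conjugate $u''$ of $u$ is free from $\langle W,u'T\rangle$. It still satisfies $e\sim u''\sim e'$. The triples $(e,u',u'')$ and $(e',u',u'')$ are compatible by (i). The first gives $u'\sim u''$, and then the second gives $e'\sim u'$. This proves the claim.

For arbitrary copies, put $e\approx e'$ if $e\sim u\sim e'$ for some $u$ free from $\langle eT,e'T\rangle$. This relation is symmetric and $G_R$-invariant, and it is reflexive by (ii). If $e\approx e'\approx e''$, choose $u'\sim e$ free from the subalgebra generated by all three images. Two applications of the claim give $e''\sim u'$. So $\approx$ is an equivalence relation. By (i) and (ii), it agrees with $\sim$ on compatible pairs.

The $\approx$-class of $\mathrm{id}_T$ contains $v|_T$. It is therefore preserved by both $G_T$ and $G_{vT}$. These groups generate $G_R$, by (2.1) and Lemma 2.2(2). As $G_R$ is transitive on copies, there is only one class. In particular all special copies are equivalent, so $V=H_R$. $\square$

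**Proposition 3.4.** *Let $S,S'\subseteq N$ and $C\supseteq\pi S\cup\pi S'$. Then $\Gamma_{S,C}$ is connected, and*
$$\langle\Gamma_{S,C},\Gamma_{S',C}\rangle=\Gamma_{S\cap S',C}.$$

*Proof.* By Lemma 3.2(1), the map $\Gamma_{S,C}\to G_C$ is onto, with kernel $H_S$.

Let $\Lambda\leq\Gamma_{S,C}$ be open and of finite index. It contains some $\Gamma_{T,C'}$ with $T\supseteq S$. Its image in $G_C$ contains $G_{C'}$, so it is all of $G_C$ by (2.1). Lemma 3.2(3) gives $h_1,h_2,\ldots\in H_S$ such that the $h_iT$ are pairwise free over $S$. Two of the $h_i$ lie in the same left coset of $\Lambda\cap H_S$. Lemma 3.3 now gives $H_S\leq\Lambda$, and so $\Lambda=\Gamma_{S,C}$.

For the second assertion, put $R=S\cap S'$, $T=\langle S,S'\rangle$ and $V=\langle H_S,H_{S'}\rangle$. It suffices to show that $V=H_R$. Choose $g\in G_R$ with $T\downarrow_RgT$. By (2.1) we can write $g=g_1\cdots g_n$, where $g_i\in G_{S_i}$ and $S_i\in\{S,S'\}$.

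Put $v_0=1$. Using Lemma 3.2(3), successively choose $v_i\in v_{i-1}H_{S_i}$ such that
$$\langle v_0T,\dots,v_{i-1}T\rangle\downarrow_{v_{i-1}S_i}v_iT.$$
The maps $g_1\cdots g_{i-1}v_{i-1}^{-1}$ and $g_1\cdots g_iv_i^{-1}$ agree on $v_{i-1}S_i$. By induction, there is a single homomorphism $\theta$ with $\theta v_i=g_1\cdots g_i$ on $T$ for all $i$. It is the identity on $T$ and agrees with $gv_n^{-1}$ on $v_nT$. Hence $T\downarrow_Rv_nT$ by Lemma 2.2(1), and Lemma 3.3 applies. $\square$

## 4. From invariance to compact groups

### 4.1 Independence in the thickening

Fix a system $\mathcal X$, and let $\mathcal X_N=\bigvee_{T\subseteq N}\mathcal X_T$. An elementary map defined on $T$ acts on $\mathcal X_T$ through any of its extensions to $G$. These actions are consistent as $T$ grows. Thus $\Gamma$ acts continuously on $\mathcal X_N$, and $s$ induces a measure-preserving embedding $\phi\mapsto s\phi$ of $\mathcal X$ into $\mathcal X_N$, with $s\mathcal X_C=\mathcal X_{sC}$.

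**Lemma 4.1.** *For $S\subseteq N$, the events of $\mathcal X_N$ fixed by $H_S$ are exactly those of $\mathcal X_S$.*

*Proof.* Events in $\mathcal X_S$ are clearly fixed. Let $f\in L^2(\mathcal X_N)$ be fixed by $H_S$ and orthogonal to $L^2(\mathcal X_S)$. For $S\subseteq T\subseteq N$, put $f_T=\mathbb E[f\mid\mathcal X_T]$, and choose $h\in H_S$ with $T\cap hT=S$. By (2.2), $\langle f_T,hf_T\rangle=0$. Hence
$$\|f\|_2^2=\langle f,hf\rangle\leq2\|f\|_2\|f-f_T\|_2.$$
Letting $T$ exhaust $N$ gives $f=0$. $\square$

Let $\mathcal B\subseteq\mathcal X_N$ be $\Gamma$-invariant. We take eigenvectors in $\mathcal X_N$ relative to $\mathcal B$. For $S\subseteq N$ and $A\subseteq M$, define the directed joins
$$\mathcal Z_S=\bigvee_{C\supseteq\pi S}\mathcal Z(\Gamma_{S,C}),\qquad\mathcal K_A=\bigvee_{S\subseteq\pi^{-1}(A)}\mathcal Z_S.$$
These algebras increase with $S$ and $A$. We have $\mathcal X_S\subseteq\mathcal Z_S$ and $\gamma\mathcal K_A=\mathcal K_{\bar\gamma A}$ for $\gamma\in\Gamma$. Combining Proposition 3.4, Corollary 2.5 and Lemma 2.9(4), and letting $C$ exhaust $M$, we get
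$$\mathcal Z_S\text{ and }\mathcal Z_{S'}\text{ are independent over }\mathcal Z_{S\cap S'}.\tag{4.1}$$

Because $\Gamma_{S,C}$ preserves every $\mathcal K_A$ with $A\subseteq C$, this pairwise independence can be promoted to joint independence.

**Proposition 4.2.** *Let $A_0$ have least cardinality subject to $\mathcal K_{A_0}\neq\mathcal B$, and let $\mathcal O=\{gA_0\mid g\in G\}$. Then the algebras $(\mathcal K_A)_{A\in\mathcal O}$ are independent over $\mathcal B$.*

*Proof.* Let $A_1,\dots,A_k\in\mathcal O$ be distinct. We may assume by induction that $\mathcal K_{A_2},\dots,\mathcal K_{A_k}$ are independent over $\mathcal B$. Fix $S\subseteq\pi^{-1}(A_1)$ and $C\supseteq A_1\cup\dots\cup A_k$, and put $\Lambda=\Gamma_{S,C}$. Each $\mathcal K_{A_j}$ is $\Lambda$-invariant.

Let $j\geq2$ and $S'\subseteq\pi^{-1}(A_j)$. Then $\mathcal Z_{S\cap S'}\subseteq\mathcal K_{A_1\cap A_j}=\mathcal B$ by minimality. So (4.1) shows that $\mathcal Z_S$ and $\mathcal K_{A_j}$ are independent over $\mathcal B$. In particular, $\mathcal Z(\Lambda)\cap\mathcal K_{A_j}=\mathcal B$.

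Lemma 2.9(3) now gives $\mathcal Z(\Lambda)\cap\bigvee_{j\geq2}\mathcal K_{A_j}=\mathcal B$. By Lemma 2.9(1), these two algebras are independent over $\mathcal B$. As $S$ and $C$ grow, $\mathcal Z(\Lambda)$ increases to $\mathcal K_{A_1}$. $\square$

### 4.2 Returning to the original structure

**Proposition 4.3.** *Let $\mathcal Y\subsetneq\mathcal X$ be a factor. There is a factor $\mathcal Y'$ with $\mathcal Y\subsetneq\mathcal Y'\subseteq\mathcal X$ which embeds, equivariantly and over $\mathcal Y$, in an orbit tower over $\mathcal Y$ of height at most two.*

*Proof.* Arrays with the same conditional law given $\mathcal Y$ generate isomorphic extensions of $\mathcal Y$. So it is enough to find an array in $\mathcal X$ which is not $\mathcal Y$-measurable, and to reproduce its conditional law in such a tower.

Call a $\Gamma$-invariant $\mathcal B\subseteq\mathcal X_N$ **neutral** if
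$$\mathbb E[s\phi\mid\mathcal B]=s\,\mathbb E[\phi\mid\mathcal Y]\quad\text{for all }\phi\in L^2(\mathcal X).\tag{4.2}$$
The algebra $\mathcal Y_N=\bigvee_{T\subseteq N}\mathcal Y_T$ is neutral. Indeed, on each $\mathcal X_C$ the map $s$ agrees with an element of $G$, and $\mathbb E[\cdot\mid\mathcal Y]$ commutes with $G$. Neutrality passes to joins of chains by martingale convergence. We may therefore fix a maximal neutral $\mathcal B$.

By (4.2), $s\phi$ is $\mathcal B$-measurable exactly when $\phi$ is $\mathcal Y$-measurable. Some $\mathcal X_C$ is not contained in $\mathcal Y$, and then $\mathcal K_C\neq\mathcal B$. Take $A_0$ and $\mathcal O$ as in Proposition 4.2.

**Case 1: $\mathcal X_{A_0}\not\subseteq\mathcal Y$.**

Since $s\mathcal X_A\subseteq\mathcal K_A$, Proposition 4.2 and (4.2) show that the $(\mathcal X_A)_{A\in\mathcal O}$ are independent over $\mathcal Y$. Choose $\phi\in L^\infty(\mathcal X_{A_0})$ which is not $\mathcal Y$-measurable. For each elementary $c\colon A_0\to M$, put $\phi_c=c\phi$. Let $P$ be the finite group of elementary permutations of $A_0$, and let $\nu_c$ be the conditional law of $(\phi_{cp})_{p\in P}$ given $\mathcal Y$.

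Adjoin to $\mathcal Y$ independent uniform variables $\zeta_c,\zeta'_c$ on the circle. This is an orbit extension. For each $A\in\mathcal O$, select the $c$ with image $A$ for which $\zeta_c$ has least argument. Apply a fixed Borel sampling map to $(\nu_c,\zeta'_c)$ to obtain a vector $(\phi'_{cp})_{p\in P}$ with law $\nu_c$. The construction is equivariant, and $(\phi'_c)$ has the same conditional law as $(\phi_c)$.

**Case 2: $\mathcal X_A\subseteq\mathcal Y$ for all $A\in\mathcal O$.**

*Step 1: a new variable which is a contraction of tensors.* The algebra $\bigvee_{A\in\mathcal O}\mathcal K_A$ is $\Gamma$-invariant and strictly contains $\mathcal B$, so it is not neutral. Hence there are distinct $A_1,\dots,A_k\in\mathcal O$, some $C$ containing them, and a bounded $\mathcal X_{sC}$-measurable $f$ such that
$$\mathbb E[f\mid\mathcal B]=0,\qquad f_1:=\mathbb E\Big[f\Bigm|\bigvee_j\mathcal K_{A_j}\Big]\neq0.$$
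The function $f_1$ is fixed by $\Gamma_{sC,C}$. By Lemma 2.9(3), it is measurable for $\bigvee_j(\mathcal K_{A_j}\cap\mathcal Z_{sC})$.

If $S\subseteq\pi^{-1}(A_j)$, then $S\cap sC\subseteq sA_j$. So (4.1) gives $\mathcal K_{A_j}\cap\mathcal Z_{sC}\subseteq\mathcal Z_{sA_j}$. Consequently $f$ is not orthogonal to $L^2(\bigvee_j\mathcal Z_{sA_j})$. After enlarging $C$, we can therefore find $\Gamma_{sA_j,C}$-eigenvectors $x_j$ with
$$t:=\mathbb E[\bar f\,x_1\otimes\dots\otimes x_k\mid\mathcal B]\neq0.$$
Padding with zeros, we assume that all $x_j$ take values in the same $\mathbb C^r$.

Every $\delta\in\Gamma_{sC,C}$ fixes $f$. So there are $\mathcal B$-measurable unitaries $u_j$ with
$$\delta x_j=u_jx_j,\qquad\delta t=(u_1\otimes\dots\otimes u_k)t.\tag{4.3}$$
Thus $\langle x_1\otimes\dots\otimes x_k,t\rangle$ is fixed by $\Gamma_{sC,C}$. By Lemma 4.1 it equals $s\phi$ for some $\phi\in L^\infty(\mathcal X_C)$. We have $\mathbb E[\bar f\,s\phi\mid\mathcal B]=\|t\|^2\neq0$, whereas $\mathbb E[f\mid\mathcal B]=0$. Hence $\phi$ is not $\mathcal Y$-measurable.

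*Step 2: its translates.* Let $I$ be the set of elementary maps $C\to M$, and let $J=I\times\{1,\dots,k\}$. The array we will reproduce is $\phi_c=c\phi$, for $c\in I$.

Using Lemma 3.2(1), choose $\gamma_c\in\Gamma$ with $\gamma_cs=sc$ on $C$. Put $x_{c,j}=\gamma_cx_j$ and $t_c=\gamma_ct$. Then
$$s\phi_c=\langle x_{c,1}\otimes\dots\otimes x_{c,k},t_c\rangle.\tag{4.4}$$

Let $\nu$ be the conditional law of $(x_{c,j})_{(c,j)\in J}$ given $\mathcal B$. Divide this family into blocks according to the value of $cA_j\in\mathcal O$. The block belonging to $A$ is $\mathcal K_A$-measurable and consists of $H_{sA}$-eigenvectors. By Lemma 4.1 and the case assumption, all $H_{sA}$-invariant events lie in $\mathcal B$. So Lemma 2.10 shows that the conditional law of each block is an orbit measure. The blocks are independent over $\mathcal B$ by Proposition 4.2. Therefore $\nu$ is almost surely an orbit measure.

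*Step 3: forgetting the bases.* Choose closed balls $D\subseteq\mathbb C^r$ and $D'\subseteq(\mathbb C^r)^{\otimes k}$, centred at $0$, which contain the values of the $x_j$ and of $t$. Then $\tau=((t_c)_{c\in I},\nu)$ is a $\mathcal B$-measurable random point of the compact space
$$\Omega=(D')^I\times\mathrm{Prob}(D^J).$$
The compact group $\mathbb U=\mathrm U(r)^J$ acts on $\Omega$. It acts on the $c$-th tensor by $\bigotimes_ju_{c,j}$, and on measures by pushforward. The group $G$ acts by permuting indices, and normalises $\mathbb U$.

The point $\tau$ depends on our choices of the $\gamma_c$. We show that its $\mathbb U$-orbit comes equivariantly from $\mathcal Y$.

Let $p$ be a continuous $\mathbb U$-invariant function on $\Omega$ which depends only on the tensors and the marginal belonging to a finite set $I_0\subseteq I$. Choose $C'$ containing $cC$ for all $c\in I_0$. Let $g\in G$, and take any $\gamma\in\Gamma$ with $\gamma s=sg$ on $C'$. For $c\in I_0$, we have $\gamma_{gc}^{-1}\gamma\gamma_c\in\Gamma_{sC,C}$. By (4.3),
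$$\gamma x_{c,j}=u_{c,j}x_{gc,j},\qquad\gamma t_c=\Big(\bigotimes_ju_{c,j}\Big)t_{gc}$$
for some $\mathcal B$-measurable unitaries $u_{c,j}$. The conditional laws transform by the same unitaries, so
$$\gamma\big(p(\tau)\big)=p(g^{-1}\cdot\tau).\tag{4.5}$$

First take $g=1$ and let $\gamma$ range over $H_{sC'}$. By Lemma 4.1, $p(\tau)$ is $\mathcal X_{sC'}$-measurable. It is also $\mathcal B$-measurable, so it is $s\mathcal Y_{C'}$-measurable.

Such functions $p$ are dense in $C(\Omega/\mathbb U)$, as one sees by averaging over $\mathbb U$. Hence $\mathbb U\tau=so$ for a $\mathcal Y$-measurable random point $o\in\Omega/\mathbb U$. For general $g$, equation (4.5) now says that $g(p(o))=p(g^{-1}\cdot o)$. That is, $o$ is equivariant.

*Step 4: two orbit extensions.* Given $\mathcal Y$, choose $((t'_c),\nu')$ uniformly on the orbit $o$. Then choose $(x'_{c,j})$ with law $\nu'$. Since $o$ is equivariant and $G$ normalises $\mathbb U$, each choice defines an extension of systems.

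The first extension is generated by the $t'_c$ and the moment tensors
$$\int z_{i_1}\otimes\dots\otimes z_{i_m}\otimes\overline{z_{i_{m+1}}}\otimes\dots\otimes\overline{z_{i_n}}\;d\nu'(z),\qquad i_1,\dots,i_n\in J.$$
These form an array on which $\mathbb U$ acts coordinatewise by unitaries. So the first extension is an orbit extension. The second is one too, since $\mathbb U$-translates of orbit measures are orbit measures and Step 2 applies.

Finally, put $\phi'_c=\langle x'_{c,1}\otimes\dots\otimes x'_{c,k},t'_c\rangle$. For a given point of $\Omega$, the joint law of these contractions depends only on its $\mathbb U$-orbit. Write $L$ for this law, as a function of the orbit. The conditional law of $(\phi'_c)$ given $\mathcal Y$ is $L(o)$. By (4.4), the conditional law of $(s\phi_c)$ given $\mathcal B$ is $L(so)$. By (4.2), that of $(\phi_c)$ given $\mathcal Y$ is therefore $L(o)$, as required. $\square$

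**Remark 4.4.** The proof uses only three kinds of orbit extension. One adds independent noise. One writes a family of tensors in independent Haar random bases. One chooses an independent uniform point of a compact homogeneous space for each subalgebra in a $G$-orbit.

**Theorem 4.5.** *Let $M$ be $\omega$-categorical with free algebraic closure. For every system $\mathcal X$ and every factor $\mathcal Y$, there is an equivariant embedding over $\mathcal Y$ of $\mathcal X$ into an orbit tower over $\mathcal Y$.*

*Proof.* Starting with $\mathcal Y_0=\mathcal Y$, apply Proposition 4.3 repeatedly, taking joins at limit ordinals. This gives a strictly increasing chain of factors $\mathcal Y_\alpha$. As $L^2(\mathcal X)$ is separable, it reaches $\mathcal X$ at a countable ordinal.

We construct orbit towers $\mathcal T^\alpha$ over $\mathcal Y$, each continuing the previous ones, together with coherent embeddings $\mathcal Y_\alpha\to\mathcal T^\alpha$. Start with $\mathcal T^0=\mathcal Y$. At limit ordinals, take the system generated by the earlier ones.

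At a successor, $\mathcal Y_{\alpha+1}$ embeds over $\mathcal Y_\alpha$ in a tower $\mathcal Y_\alpha\subseteq\mathcal W_1\subseteq\mathcal W_2$. Let $\mathcal T^{\alpha+1}$ be the relatively independent product of $\mathcal T^\alpha$ and $\mathcal W_2$ over $\mathcal Y_\alpha$. Conditioning additionally on $\mathcal T^\alpha$ does not change the conditional law of either generating array. So
$$\mathcal T^\alpha\subseteq\mathcal T^\alpha\vee\mathcal W_1\subseteq\mathcal T^{\alpha+1}$$
are orbit extensions, and the embedding extends to $\mathcal Y_{\alpha+1}$. $\square$

## 5. Consequences

**Corollary 5.1.** *Let $M$ be $\omega$-categorical with free algebraic closure. The invariant random expansions of $M$ are exactly the laws of equivariant measurable functions from orbit towers to the space of expansions.*

*Proof.* Any such law is invariant. Conversely, an invariant random expansion makes the space of expansions into a system. Apply Theorem 4.5 with $\mathcal Y$ trivial. $\square$

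Together with Examples 2.3(a) and (c), this proves Theorem A.

Invariant Keisler measures are particular invariant random expansions [BJM, Section 4]. Moreover, free algebraic closure is preserved by naming finitely many constants, which we add to $\Sigma$. This gives the following structural answer to [BJM, Problem 2] for our class.

**Corollary 5.2.** *Let $M$ be $\omega$-categorical with free algebraic closure, and let $A\subseteq M$ be finite. Every $G_A$-invariant Keisler measure on $M$ is the law of a random type which is an equivariant function of an orbit tower for $G_A$.*

The theorem also describes limits of finite objects. Let $V_n$ be the symplectic space of dimension $2n$ over a fixed finite field, and let $M$ be the countably infinite one. Take arbitrary colourings $\chi_n\colon V_n^d\to\{1,\dots,q\}$. For each finite subspace $C\subseteq M$, pull back $\chi_n$ along a uniformly random isometric embedding $C\to V_n$. Along a subsequence, the resulting laws converge for every $C$. By Witt's theorem, restrictions of uniform embeddings are uniform, so the limit is an invariant random expansion. Thus the limiting local statistics of the $\chi_n$ come from an orbit tower, whatever the arity $d$.

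## 6. Final questions

Our construction of the thickening uses free algebraic closure throughout. We make no claim about homogeneous $C$-relations, the other case study proposed in [BJM], or about Hrushovski constructions.

**Question 6.1.** Which $\omega$-categorical structures satisfy the conclusion of Theorem 4.5? Do all the $\omega$-stable ones?

The orbit extensions in Examples 2.8 all use abelian groups. Our proof allows arbitrary compact groups, and towers of any countable height.

**Question 6.2.** Over the trivial factor, do abelian groups suffice? Does height $\omega$ suffice?

Finally, [CGS] represents all affine-invariant processes on $\mathbb F_2^{(\omega)}$ using one explicit compact group, followed by independent noise.

**Question 6.3.** Is there a comparably explicit orbit tower which has every ergodic action of the homeomorphism group of the Cantor set as a factor?
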